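# A non-metrizable compact space with a small diagonal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hušek asked in 1977 whether every compact Hausdorff space with a small diagonal is metrizable. The answer is known to be positive under CH and under PFA. We show that it is consistently negative, so the problem is independent of ZFC. The counterexample has weight $\omega_2$, and its existence is compatible with Martin's Axiom and an arbitrarily large continuum. Its whole space of Radon measures has a small diagonal. We therefore also obtain a compact convex counterexample, and a non-separable Banach space $C(X)$ with no quotient of density $\omega_1$.

## 1. Introduction

All spaces are Hausdorff. Cascales and Orihuela [2] proved that a compact space is metrizable if the neighbourhoods of its diagonal have a base monotonically indexed by $\omega^\omega$. Hence compact subsets of a topological group with a local $\omega^\omega$-base are metrizable. This is the starting point of the study of such groups by Leiderman, Pestov and Tomita [13].

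Behind it lies a general question: how weak a condition on the diagonal $\Delta$ forces a compact space $X$ to be metrizable? It suffices that every uncountable family of neighbourhoods of $\Delta$ have an infinite subfamily whose intersection is a neighbourhood (Gartside and Morgan [7]). It also suffices that $X^2\setminus\Delta$ have a compact cover monotonically indexed by $\omega^\omega$ (Dow and Hart [5]).

The best-known open problem of this kind is due to Hušek [9]. A space $X$ has a **small diagonal** if every uncountable subset of $X^2\setminus\Delta$ has an uncountable subset whose closure misses $\Delta$.

> **Hušek's problem.** Is every compact space with a small diagonal metrizable?

### Previous results

Let $X$ be compact with a small diagonal.

* In ZFC, $X$ is metrizable if it has weight at most $\omega_1$ (Hušek [9]), or if it maps to a metrizable space with metrizable fibres (Gruenhage [8]). More generally, it is enough that $X$ map to a space of weight at most $\omega_1$ with fibres of weight at most $\omega_1$ (Dow and Hart [3]).
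* Juhász and Szentmiklóssy [12] proved that $X$ is countably tight. With Hušek's work, this gives a positive answer under CH.
* Dow and Pavlov [6] gave a positive answer under PFA.
* Dow and Hart [4] gave a positive answer in a large class of ccc extensions of models of CH, including the Cohen, random and Hechler models.

In the other direction, Juhász, Koszmider and Soukup [11] forced a compact space that is not first countable and has no non-trivial convergent $\omega_1$-sequence. Having no such sequence is weaker than having a small diagonal. To my knowledge, no consistent counterexample to Hušek's problem was known. Dow and Hart also asked whether Martin's Axiom gives a positive answer [3, Question 3.1(6)].

### New results

**Theorem 1.** *Assume CH and $\square_{\omega_1}$. There is a ccc poset $\mathbb P$ of size $\omega_2$ such that the following holds in the extension by $\mathbb P$, and in every further ccc extension. There is a compact zero-dimensional space $X$ of weight $\omega_2$ with this property:*

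$(*)$ *For every sequence $(m_\alpha)_{\alpha<\omega_1}$ of non-zero signed Radon measures on $X$, there is a clopen $W\subseteq X$ with $m_\alpha(W)\ne0$ for uncountably many $\alpha$.*

*In particular, $X$ has a small diagonal and is not metrizable.*

For the last sentence, apply $(*)$ to $m_\alpha=\delta_{x_\alpha}-\delta_{y_\alpha}$, where $x_\alpha\neq y_\alpha$. The pairs separated by a clopen set $W$ form a closed subset of $X^2$ that misses $\Delta$.

**Corollary 2.** *If ZFC is consistent, Hušek's problem is independent of ZFC. A negative answer is consistent with Martin's Axiom, with $\mathfrak c=\omega_2$ or with $\mathfrak c$ arbitrarily large.*

By the results quoted above, the weight $\omega_2$ is the least possible, and there can be no example in ZFC.

The theorem also marks a limit to the Cascales–Orihuela theorem for groups. Consider the following property of a topological group $G$.

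$(\dagger)$ For every sequence $(g_\alpha)_{\alpha<\omega_1}$ of non-identity elements, some neighbourhood of the identity omits $g_\alpha$ for uncountably many $\alpha$.

If $\omega_1<\mathfrak b$, every uncountable subset of $\omega^\omega$ has an uncountable bounded subset, so every group with a local $\omega^\omega$-base satisfies $(\dagger)$. Property $(\dagger)$ gives $G$ a small diagonal. Under CH or PFA it therefore suffices for the metrizability of compact subsets of $G$. In ZFC it does not.

**Corollary 3.** *Let $X$ be as in Theorem 1.*

1. *The space $M(X)=C(X)^*$ with the weak\* topology, the free locally convex space $L(X)$ and the free Abelian topological group $A(X)$ all satisfy $(\dagger)$. Each contains a non-metrizable compact set.*
2. *The probability measures on $X$ form a non-metrizable compact convex set with a small diagonal.*
3. *The Banach space $C(X)$ has density $\omega_2$, but every bounded operator from $C(X)$ into a Banach space of density at most $\omega_1$ has separable range. In particular, $C(X)$ has no quotient of density $\omega_1$.*

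### Method

Section 2 builds $X$ in ZFC from a labelled graph on $\omega_2$ with two combinatorial properties. Sections 3–5 force such a graph with finite conditions.

To obtain the ccc we control common lower bounds by a $\Delta$-function, an idea of Baumgartner and Shelah [1]. Forcings of this type, in which one late ordinal captures uncountably many earlier ones, were used by Rabus [14] and in [11]. Our $\Delta$-function comes from a version of Todorcevic's function $\rho$ [16, Chapter 7]; we prove what we need about it. The new ingredients are the graph, its space, and the argument of Section 5.

## 2. From a labelled graph to a compact space

A **label** is a pair $(n,l)$ with $l\le n<\omega$. A **labelled graph** is a partial function $e$ from $\{(\xi,\zeta):\xi<\zeta<\omega_2\}$ to the set of labels. The pairs in its domain are its **edges**.

Write $a\preceq_e b$ if there is a directed path, possibly of length zero, from $a$ to $b$. This is a partial order on $\omega_2$, and $a\preceq_e b$ implies $a\le b$. We drop the subscript when the graph is clear. We write $b\preceq a,a'$ for "$b\preceq a$ and $b\preceq a'$".

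Call $\zeta$ and $\zeta'$ **rivals over** $\xi$ if
$$e(\xi,\zeta)=(n,l)\quad\text{and}\quad e(\xi,\zeta')=(n,l')$$
with the same $n$ and with $l\ne l'$. Let $H=\{h\in\omega^\omega: h(n)\le n\text{ for all }n\}$. We need two properties.

**(A)** If $\zeta,\zeta'$ are rivals over $\xi$ and $b\preceq\zeta,\zeta'$, then $b\preceq\xi$.

**(G)** Let $N<\omega$, and let $\xi_\alpha<\omega_2$ and $h_\alpha\in H$ for $\alpha<\omega_1$. Then there is $\zeta<\omega_2$ such that, for uncountably many $\alpha$,
$$e(\xi_\alpha,\zeta)=(n,h_\alpha(n))\quad\text{for some }n\ge N.$$

Let $X_e$ be the set of all $x\subseteq\omega_2$ such that:

* **(X1)** if $\xi\in x$ and $(\xi,\zeta)$ is an edge, then $\zeta\in x$;
* **(X2)** if $\zeta,\zeta'\in x$ are rivals over $\xi$, then $\xi\in x$.

Each instance of these rules involves at most three coordinates. So $X_e$ is a closed subspace of $2^{\omega_2}$, and is compact and zero-dimensional.

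**Proposition 4.** *If $e$ satisfies (A) and (G), then $X=X_e$ has weight $\omega_2$ and satisfies $(*)$.*

*Proof.* Put $U_\xi=\{x\in X:\xi\in x\}$, a clopen set.

By (A), the set ${\uparrow}b=\{a:b\preceq a\}$ belongs to $X$ for each $b<\omega_2$. If $\xi<\eta$, then ${\uparrow}\eta\in U_\eta\setminus U_\xi$. Thus $X$ has $\omega_2$ distinct clopen sets, and its weight is $\omega_2$.

By (X1), $U_\xi\subseteq U_\zeta$ for every edge $(\xi,\zeta)$. Define open sets
$$O(\xi,n,l)=\bigcup\{U_\zeta\setminus U_\xi:\ e(\xi,\zeta)=(n,l)\}.$$
By (X2), for fixed $\xi$ and $n$ the $n+1$ sets $O(\xi,n,l)$, $l\le n$, are pairwise disjoint.

Let $m_\alpha$ ($\alpha<\omega_1$) be signed Radon measures, normalized so that $|m_\alpha|(X)=1$. For finite $F\subseteq\omega_2$ put $U_F=\bigcap_{\xi\in F}U_\xi$, with $U_\emptyset=X$. By the Stone–Weierstrass theorem, the indicators of the sets $U_F$ span a dense subspace of $C(X)$. So there are finite sets $F_\alpha$ with $m_\alpha(U_{F_\alpha})\ne0$.

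Passing to an uncountable subsequence, we may assume that for fixed $k$ and $\varepsilon>0$,
$$F_\alpha=\{\xi^1_\alpha,\dots,\xi^k_\alpha\},\qquad |m_\alpha(U_{F_\alpha})|>\varepsilon .$$
If $k=0$, take $W=X$. Otherwise choose $N$ with $k/(N+1)<\varepsilon$. By disjointness there are $h^i_\alpha\in H$ such that
$$|m_\alpha|\big(O(\xi^i_\alpha,n,h^i_\alpha(n))\big)\le\frac1{n+1}\qquad\text{for all }n.$$

Apply (G) for $i=1,\dots,k$ in turn, each time to the uncountable set of indices left by the previous application. We obtain ordinals $\zeta^1,\dots,\zeta^k$ and an uncountable $I\subseteq\omega_1$ such that, for $\alpha\in I$ and $1\le i\le k$,
$$U_{\xi^i_\alpha}\subseteq U_{\zeta^i}\qquad\text{and}\qquad|m_\alpha|\big(U_{\zeta^i}\setminus U_{\xi^i_\alpha}\big)\le\frac1{N+1}.$$
Let $W=\bigcap_i U_{\zeta^i}$. For $\alpha\in I$ we have $U_{F_\alpha}\subseteq W$ and $|m_\alpha|(W\setminus U_{F_\alpha})\le k/(N+1)<\varepsilon$. Hence $m_\alpha(W)\neq0$. ∎

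It remains to force a graph satisfying (A) and (G).

## 3. The function $\rho$

Write $\vee$ for the maximum of ordinals, and put $\operatorname{acc}(C)=\{\lambda\in C:\lambda=\sup(C\cap\lambda)>0\}$. The principle $\square_{\omega_1}$ provides, for each non-zero limit $\beta<\omega_2$, a club $C_\beta\subseteq\beta$ of order type at most $\omega_1$, such that $C_\lambda=C_\beta\cap\lambda$ whenever $\lambda\in\operatorname{acc}(C_\beta)$.

The following lemma is due to Todorcevic [16]. We include a proof for completeness.

**Lemma 5.** *Assume $\square_{\omega_1}$. There is a symmetric function $\rho:\omega_2\times\omega_2\to\omega_1$, with $\rho(a,a)=0$, such that:*

* **(ρ1)** *$\{a<b:\rho(a,b)\le\nu\}$ is countable for all $b<\omega_2$ and $\nu<\omega_1$.*
* **(ρ2)** *$\rho(a,b)\le\rho(a,c)\vee\rho(b,c)$ whenever $c\ge\min(a,b)$.*
* **(ρ3)** *Every uncountable $\Delta$-system of finite subsets of $\omega_2$, with root $R$, has distinct members $u,v$ with the following property. If one of $a,a'$ lies in $u\setminus R$ and the other in $v\setminus R$, and if $c\in R$ and $c<a'$, then $\rho(a,c)\le\rho(a,a')$.*

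*Proof.* Property (ρ2) is equivalent to
$$\rho(a,b)\vee\rho(b,\beta)=\rho(a,\beta)\vee\rho(b,\beta)\qquad(a<b<\beta).\tag{1}$$
We define $\rho(a,\beta)$ for $a<\beta$ by recursion on $\beta$. We maintain (ρ1), (1) and the following two properties.

(i) If $\lambda\in\operatorname{acc}(C_\beta)$, then $\rho(a,\beta)=\rho(a,\lambda)$ for all $a<\lambda$.

(ii) If $\lambda\le\beta$ is a non-zero limit ordinal, then $\rho(a,\beta)\ge\rho(a,\lambda)$ for all sufficiently large $a<\lambda$.

*Case 1: $\beta=\gamma+1$.* Put $\rho(a,\beta)=\rho(a,\gamma)$ for $a\le\gamma$. The required properties are inherited from $\gamma$.

*Case 2: $\beta$ is a limit and $\operatorname{acc}(C_\beta)$ is bounded in $\beta$.* Then $\beta$ has cofinality $\omega$. Let $\beta_0=\max(\operatorname{acc}(C_\beta)\cup\{0\})$ and choose $\beta_0<\beta_1<\cdots$ cofinal in $\beta$. Put
$$\nu_n=\operatorname{otp}(C_\beta)\vee\max_{i,j\le n}\rho(\beta_i,\beta_j),$$
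$$\rho(a,\beta)=\begin{cases}\rho(a,\beta_0)&\text{if }a<\beta_0,\\ \nu_n\vee\rho(a,\beta_n)&\text{if }n\geq1\text{ and }\beta_{n-1}\le a<\beta_n.\end{cases}$$
Properties (ρ1), (i) and (ii) follow from the same properties of the $\beta_n$.

By (1) below $\beta$, we have $\rho(a,\beta)\vee\nu_n=\rho(a,\beta_n)\vee\nu_n$ for all $a<\beta_n$. So, if $a<b$ and $\beta_{n-1}\le b<\beta_n$, then
$$\rho(a,\beta)\vee\rho(b,\beta)=\rho(a,\beta_n)\vee\rho(b,\beta_n)\vee\nu_n=\rho(a,b)\vee\rho(b,\beta_n)\vee\nu_n=\rho(a,b)\vee\rho(b,\beta).$$
For $b<\beta_0$, equation (1) is inherited from $\beta_0$.

*Case 3: $\operatorname{acc}(C_\beta)$ is cofinal in $\beta$.* By (i) below $\beta$, the functions $\rho(\cdot,\lambda){\restriction}\lambda$ for $\lambda\in\operatorname{acc}(C_\beta)$ extend one another. Let $\rho(\cdot,\beta){\restriction}\beta$ be their union. Then (1), (i) and (ii) are inherited, and so is (ρ1) if $\beta$ has countable cofinality.

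Suppose $\operatorname{cf}\beta=\omega_1$ and $\nu<\omega_1$. Take $\lambda\in\operatorname{acc}(C_\beta)$ with $\operatorname{otp}(C_\lambda)>\nu$. For $a\in[\lambda,\beta)$, let $\lambda'$ be the least member of $\operatorname{acc}(C_\beta)$ above $a$. Case 2 applies to $\lambda'$ and gives
$$\rho(a,\beta)=\rho(a,\lambda')\ge\operatorname{otp}(C_{\lambda'})>\nu.$$
So (ρ1) for $\beta$ follows from (ρ1) for $\lambda$.

*Proof of (ρ3).* Let $\mathcal A$ be a $\Delta$-system of size $\omega_1$ with root $R$. For a large regular $\chi$, take a countable $K\prec H(\chi)$ containing $\mathcal A$, $R$, $\rho$ and the square sequence. Choose $u\in\mathcal A$ with $u\cap K=R\ne u$.

For $\theta\in u\setminus R$, let $\mu_\theta$ be the least element of $K\cap\omega_2$ above $\theta$. It exists because $\bigcup\mathcal A$ is bounded in $\omega_2$. Put $\lambda_\theta=\sup(K\cap\mu_\theta)\le\theta$. By elementarity, $\operatorname{cf}\mu_\theta=\omega_1$ and $\lambda_\theta\in\operatorname{acc}(C_{\mu_\theta})$.

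Choose $\gamma_\theta\in K\cap\lambda_\theta$ so large that every $\eta\in[\gamma_\theta,\lambda_\theta)$ satisfies:

(a) $\rho(\eta,\mu_\theta)\ge\rho(c,\mu_\theta)$ for all $c\in R$;

(b) for each $\theta'\in u\setminus R$, either $\theta'<\eta$ or $\rho(\eta,\theta')\ge\rho(\eta,\mu_\theta)$.

For (a), the exceptions below $\mu_\theta$ form a countable set that belongs to $K$, so they are bounded by a member of $K\cap\mu_\theta$. For (b), take $\gamma_\theta$ above those $\theta'$ that are below $\lambda_\theta$, and use (i) and (ii) for the others.

The set $u\setminus R$ lies in $\bigcup_\theta[\gamma_\theta,\mu_\theta)$, and this union belongs to $K$. By elementarity, there is $v\in\mathcal A\cap K$ with $v\setminus R$ contained in the same union. Let $\eta\in v\setminus R$, $\theta'\in u\setminus R$ and $c\in R$. We claim that
$$\rho(\eta,c)\le\rho(\eta,\theta').\tag{2}$$

Suppose first that $\theta'<\eta$. The set $\{a<\eta:\rho(a,\eta)\le\rho(\eta,c)\}$ is countable and belongs to $K$, so it is contained in $K$ and omits $\theta'$. This gives (2).

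Otherwise, choose $\theta$ with $\eta\in[\gamma_\theta,\mu_\theta)$. Since $\eta\in K$, we have $\eta<\lambda_\theta$. Now (ρ2), (a) and (b) give $\rho(\eta,c)\le\rho(\eta,\mu_\theta)\le\rho(\eta,\theta')$.

Inequality (2) is (ρ3) for $(a,a')=(\eta,\theta')$. If $c<\eta$, then (ρ2) and (2) give
$$\rho(\theta',c)\le\rho(\theta',\eta)\vee\rho(c,\eta)=\rho(\theta',\eta),$$
which is (ρ3) for $(a,a')=(\theta',\eta)$. ∎

Fix such a $\rho$ and define
$$f(a,b)=\{d\le\min(a,b):\ \rho(d,a)\le\rho(a,b)\}.$$
This set contains $\min(a,b)$ and is countable by (ρ1). By (ρ2), $f(a,b)=f(b,a)$. Directly from the definition,
$$b\le c\ \text{ and }\ \rho(a,b)\le\rho(a,c)\quad\Longrightarrow\quad f(a,b)\subseteq f(a,c).\tag{3}$$

## 4. The forcing

In a labelled graph, call $a$ and $a'$ **linked** if there are $z\succeq a$ and $z'\succeq a'$ that are either equal or rivals over some ordinal. If $a,a'$ are linked, $c\preceq a$ and $c'\preceq a'$, then $c,c'$ are linked.

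Let $\mathbb P$ be the set of finite labelled graphs that satisfy (A) and the following condition.

**(B)** If $a,a'$ are linked and $b\preceq a,a'$, then there is $d\in f(a,a')$ with $b\preceq d\preceq a,a'$.

Order $\mathbb P$ by reverse inclusion. The **support** of a graph is the set of endpoints of its edges. Conditions (A) and (B) need only be checked for ordinals in the support.

**Lemma 6.** *$\mathbb P$ is ccc.*

*Proof.* Take an uncountable set of conditions. Only countably many conditions have a given support. After thinning out, we may assume that the supports form an uncountable $\Delta$-system with root $R$, and that:

* the increasing bijection between any two supports fixes $R$ pointwise and is an isomorphism of the labelled graphs;
* each support meets the countable set $\bigcup_{c,c'\in R}f(c,c')$ only inside $R$.

Choose two of the conditions, $p$ and $r$, whose supports $u$ and $v$ are as in (ρ3). They agree on pairs from $R$, so $s=p\cup r$ is a labelled graph. We show that $s\in\mathbb P$. The situation is symmetric in $p$ and $r$. Unless stated otherwise, $\preceq$ and "linked" refer to $s$.

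Let $\varphi:u\cup v\to u$ be the identity on $u$ and the increasing bijection on $v$. It sends each edge of $s$ to an edge of $p$ with the same label. It therefore preserves $\preceq$, rivalry and linkedness. This gives the first of three facts.

*Fact 1.* On $u$, the relations $\preceq$ and "linked" are the same in $s$ as in $p$. The same holds for $v$ and $r$.

*Fact 2.* If $b\preceq a$, with one of $a,b$ in $u$ and the other in $v$, then $b\preceq c\preceq a$ for some $c\in R$.

This holds because no edge joins $u\setminus R$ and $v\setminus R$.

*Fact 3.* If $a,a'\in u$ are linked and $b\preceq a,a'$, then $b\preceq b'\preceq a,a'$ for some $b'\in u$.

This is trivial if $b\in u$, so let $b\in v$. By Fact 2 there are $c,c'\in R$ with $b\preceq c\preceq a$ and $b\preceq c'\preceq a'$. Then $c,c'$ are linked. By Fact 1 and (B) for $r$, there is $b'\in f(c,c')\cap v$ with $b\preceq b'\preceq c,c'$. By the thinning, $b'\in R$. This proves Fact 3.

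*Verification of (A).* Let $\zeta,\zeta'$ be rivals over $\xi$, and let $b\preceq\zeta,\zeta'$.

Suppose $\xi\in R$. By symmetry we may assume $b\in u$. In $p$, the ordinals $\varphi(\zeta),\varphi(\zeta')$ are rivals over $\xi$ and lie above $b$. So $b\preceq\xi$.

Suppose $\xi\notin R$, say $\xi\in u\setminus R$. Then both edges $(\xi,\zeta)$ and $(\xi,\zeta')$ belong to $p$. Rivals are linked, so Fact 3 gives $b'\in u$ with $b\preceq b'\preceq\zeta,\zeta'$. By Fact 1 and (A) for $p$, we have $b'\preceq\xi$.

*Verification of (B).* Let $a,a'$ be linked and $b\preceq a,a'$. If $a,a'\in u$, apply Fact 3 and then (B) for $p$. The case $a,a'\in v$ is symmetric.

In the remaining case, by symmetry we may assume that $b\in u$, $a\in u\setminus R$ and $a'\in v\setminus R$. By Fact 2 there is $c\in R$ with $b\preceq c\preceq a'$. Then $c<a'$, and $a,c$ are linked. By Fact 1 and (B) for $p$, there is $d\in f(a,c)$ with $b\preceq d\preceq a,c$. In particular $d\preceq a'$. By (ρ3) and (3), $f(a,c)\subseteq f(a,a')$, so $d$ is as required. ∎

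The next lemma says when a new top vertex can be attached by a single edge.

**Lemma 7.** *Let $p\in\mathbb P$, let $(n,l)$ be a label, and let $\xi<\zeta<\omega_2$, with the support of $p$ contained in $\zeta$. Assume:*

**(E)** *If $p(\xi,\eta)=(n,l')$ with $l'\ne l$, and if $a\preceq_p\eta$ and $b\preceq_p a,\xi$, then there is $d\in f(a,\zeta)$ with $b\preceq_p d\preceq_p a,\xi$.*

*Let $q$ be obtained from $p$ by adding the edge $(\xi,\zeta)$ with label $(n,l)$. Then $q\in\mathbb P$.*

*Proof.* The orders $\preceq_q$ and $\preceq_p$ agree away from $\zeta$, and $\zeta$ is $\preceq_q$-maximal. For $b\ne\zeta$, we have $b\preceq_q\zeta$ if and only if $b\preceq_p\xi$. The only new rivalries are over $\xi$, between $\zeta$ and an $\eta$ as in (E). A common lower bound of such a pair differs from $\zeta$, so it lies below $\xi$. Thus (A) holds for $q$.

For (B), let $a,a'$ be linked in $q$, with witnesses $z,z'$, and let $b\preceq_q a,a'$.

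Suppose first that $a,a'\ne\zeta$. We show that $a,a'$ are linked in $p$, so that (B) for $p$ applies. This is clear if $z,z'\neq\zeta$. If $z=z'=\zeta$, then $a$ and $a'$ both lie below $\xi$. If one witness is $\zeta$ and the other is a rival $\eta$ of $\zeta$, then $a$ and $a'$ both lie below $\eta$, because $\xi\preceq_p\eta$.

Now suppose that $a'=\zeta$, so $z'=\zeta$. If $a\preceq_q\zeta$, take $d=a$. Otherwise $a\preceq_p\eta$ for some rival $\eta$ of $\zeta$, and $b\preceq_p a,\xi$. Then (E) supplies $d$. ∎

## 5. The generic graph has property (G)

Let $\dot e$ name the union of the generic filter on $\mathbb P$. Any finitely many of its edges lie in a single condition, so it satisfies (A). This remains true in every larger universe.

For (G), the difficulty is that a condition deciding $h_\alpha(n)$ might forbid the edge we want. We prevent this by first adding a reflected copy of that edge for every possible value of $h_\alpha(n)$.

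**Lemma 8.** *Assume CH. If $\dot{\mathbb Q}$ is a $\mathbb P$-name for a ccc poset, then $\mathbb S=\mathbb P*\dot{\mathbb Q}$ forces that $\dot e$ satisfies (G).*

*Proof.* By Lemma 6, $\mathbb S$ is ccc, so it preserves cardinals. Fix $N<\omega$ and a condition $s\in\mathbb S$ forcing that $\dot\xi_\alpha<\omega_2$ and $\dot h_\alpha\in H$ for all $\alpha<\omega_1$. We find an extension of $s$ forcing the conclusion of (G).

Let $\chi$ be a large regular cardinal. By CH there is $M\prec H(\chi)$ of size $\omega_1$ that is closed under countable sequences and contains $\rho$, $\mathbb P$, $\mathbb S$, $s$ and the sequence of names. Then $\omega_1\subseteq M$, and $\mu=M\cap\omega_2$ is a limit ordinal below $\omega_2$. Every condition in $\mathbb P\cap M$ has support contained in $\mu$.

**Claim.** *For each $\alpha<\omega_1$ there are $n\ge N$ and $s_\alpha\le s$ such that*
$$s_\alpha\Vdash\dot e(\dot\xi_\alpha,\mu)=(n,\dot h_\alpha(n)).$$

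*Step 1: reflect $\mu$.* In $M$, choose $(p_0,\dot t_0)\le s$ forcing $\dot\xi_\alpha=\xi$ for some $\xi<\mu$. Choose $n\ge N$ such that no label of the form $(n,l)$ occurs in $p_0$. Put
$$D=\{a<\mu:\rho(a,\mu)<\rho(\xi,\mu)\},\qquad g(a)=\rho(a,\mu)\quad(a\in D).$$
By (ρ1), $D$ is countable. Since $M$ is closed under countable sequences, $D$ and $g$ belong to $M$.

Let $T$ be the set of $\zeta\in(\xi,\omega_2)$ such that
$$\{a<\zeta:\rho(a,\zeta)<\rho(\xi,\zeta)\}=D\qquad\text{and}\qquad\rho(a,\zeta)=g(a)\ \text{ for all }a\in D.$$
Then $T\in M$ and $\mu\in T$. By elementarity, $T\cap\mu$ is unbounded in $\mu$. Choose $\zeta_0<\dots<\zeta_n$ in $T\cap\mu$, above the support of $p_0$.

*Step 2: add the copies.* For $j=0,\dots,n$ in turn, add to $p_0$ the edge $(\xi,\zeta_j)$ with label $(n,j)$. We check (E) at stage $j$.

By the choice of $n$, the ordinal $\eta$ in (E) is $\zeta_i$ for some $i<j$. If $a\preceq\zeta_i$, then $a\preceq\xi$ or $a=\zeta_i$. In the first case take $d=a$. In the second case take $d=\xi$. To justify this, note that $D\subseteq\zeta_i$, so $\zeta_i\notin D$. Since $\zeta_j\in T$, it follows that $\rho(\xi,\zeta_j)\le\rho(\zeta_i,\zeta_j)$, that is, $\xi\in f(\zeta_i,\zeta_j)$.

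By Lemma 7 we obtain a condition $p_1\le p_0$, and $p_1\in M$.

*Step 3: decide the label and add the edge to $\mu$.* In $M$, choose $(p_2,\dot t_2)\le(p_1,\dot t_0)$ forcing $\dot h_\alpha(n)=l$ for some $l\le n$. The support of $p_2$ is contained in $\mu$. We check (E) for adding to $p_2$ the edge $(\xi,\mu)$ with label $(n,l)$.

Work in $p_2$. Suppose that $p_2(\xi,\eta)=(n,l')$ with $l'\ne l$, that $a\preceq\eta$, and that $b\preceq a,\xi$. Note that $a<\mu$.

* *Suppose $a\notin D$.* Then $\rho(\xi,\mu)\le\rho(a,\mu)$, so $\rho(a,\xi)\le\rho(a,\mu)$ by (ρ2). By (3), $f(a,\xi)\subseteq f(a,\mu)$. The ordinals $a$ and $\xi$ are linked, since both lie below $\eta$. So (B) gives $d\in f(a,\xi)\subseteq f(a,\mu)$ with $b\preceq d\preceq a,\xi$.

* *Suppose $a\in D$.* Then $\rho(a,\zeta_l)=\rho(a,\mu)$, so $f(a,\zeta_l)\subseteq f(a,\mu)$ by (3). Since $\eta$ and $\zeta_l$ are rivals over $\xi$, the ordinals $a$ and $\zeta_l$ are linked. Also $b\preceq a$ and $b\preceq\xi\preceq\zeta_l$. So (B) gives $d\in f(a,\zeta_l)\subseteq f(a,\mu)$ with $b\preceq d\preceq a,\zeta_l$. Now $d\preceq\eta,\zeta_l$, and (A) yields $d\preceq\xi$.

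Thus (E) holds. By Lemma 7, adding the edge gives a condition $p_3\le p_2$. The condition $s_\alpha=(p_3,\dot t_2)$ proves the Claim.

Finally, some extension of $s$ forces that $s_\alpha$ belongs to the generic filter for uncountably many $\alpha$. Otherwise $s$ would force the set of such $\alpha$ to be bounded in $\omega_1$. By the ccc, $s$ would then force this set to be contained in one fixed $\beta<\omega_1$, which is impossible because $s_\beta\le s$. Such an extension of $s$ forces the conclusion of (G) with $\zeta=\mu$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* The poset $\mathbb P$ has size $\omega_2$ and is ccc by Lemma 6. Work in the extension by $\mathbb P$, or in any further ccc extension. The generic graph $e$ satisfies (A), and it satisfies (G) by Lemma 8. Apply Proposition 4 to the space $X_e$ computed in that model. ∎

*Proof of Corollary 2.* In $L$, both GCH and $\square_{\omega_1}$ hold [10]. So Hušek's problem has a positive answer in $L$ by [9, 12], and a negative answer in the extension of $L$ by $\mathbb P$.

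Let $\kappa\ge\omega_2$ be regular. Since $\mathbb P$ is ccc and has size $\omega_2$, that extension satisfies $\kappa^{<\kappa}=\kappa$. By the theorem of Solovay and Tennenbaum [15], it has a further ccc extension satisfying Martin's Axiom and $\mathfrak c=\kappa$. Theorem 1 applies there. ∎

*Proof of Corollary 3.* (1) Given non-zero $m_\alpha\in M(X)$, property $(*)$ yields a clopen $W$ and an $\varepsilon>0$ with $|m_\alpha(W)|\ge\varepsilon$ for uncountably many $\alpha$. This is $(\dagger)$ for $M(X)$.

The map $x\mapsto\delta_x$ extends to continuous injective homomorphisms from $L(X)$ and $A(X)$ into $M(X)$. So these groups satisfy $(\dagger)$ as well. All three groups contain a copy of $X$.

(2) Applying $(\dagger)$ to differences shows that $M(X)$ has a small diagonal. Hence so does its compact convex subset of probability measures. That subset contains a copy of $X$, so it is not metrizable.

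(3) The density of $C(X)$ equals the weight of $X$. Suppose that $S:C(X)\to Y$ is a bounded operator with dense range, where $Y$ has density $\omega_1$. Write $Y$ as an increasing union of closed separable subspaces $Y_\alpha$, $\alpha<\omega_1$. Choose non-zero $y^*_\alpha\in Y^*$ vanishing on $Y_\alpha$.

The measures $m_\alpha=S^*y^*_\alpha$ are non-zero, because $S$ has dense range. For each clopen $W$, the vector $S\mathbf 1_W$ lies in some $Y_\beta$, so $m_\alpha(W)=0$ for all $\alpha\ge\beta$. This contradicts $(*)$. Hence the closed range of a bounded operator on $C(X)$, meaning the closure of its range, never has density exactly $\omega_1$. ∎
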